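\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amssymb, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\title{Van der Waals Crystals have Facets\\ in Every Rational Direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the equilibrium shape of the three-dimensional Ising
ferromagnet, or lattice gas, with a general pair interaction. Landau
predicted in 1950 that van der Waals forces give a crystal a facet in
every rational direction. We prove that each of these facets is present
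at all sufficiently low positive temperatures. For instance, with the
interaction $|x|^{-6}$ the crystal has at least $c/T$ facets at low
temperature $T$, and the fraction of its surface that they cover tends
to one as $T\to0$. More generally, for every ferromagnetic interaction
$J$ with a finite first moment, a plane containing two independent
lattice vectors with $J\ge T$ gives rise to a facet and to a rigid
interface.
\end{abstract}

\section{Introduction}

This paper is about the flat faces, or \emph{facets}, of a crystal in
equilibrium with its vapor. We use the standard microscopic model, in
which atoms occupy sites of $\Z^3$ and attract each other in pairs. This
is the ferromagnetic Ising model. The shape of the crystal is determined
by the surface tension through the Wulff construction, and a facet
corresponds to a conical singularity of the surface tension. We ask in
which directions such singularities occur at positive temperature.

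The question goes back to Landau~\cite{Lan}. He argued that the long tail
of the van der Waals attraction makes the surface tension singular in
\emph{every} rational direction. His argument ignores thermal
fluctuations, and these are now believed to destroy each facet above its
own roughening temperature. The prediction, in its modern form, is that
all of these temperatures are positive, so that more and more facets
appear on cooling; see~\cite{Ein,RW} for the physical theory. This is
known as devil's staircase faceting, and some sixty types of facets have
been observed on a single crystal~\cite{PSRI}.

A second source of the question is the theory of crystal growth. Burton,
Cabrera and Frank~\cite{BCF} estimated the roughening temperature of a
face by the critical temperature of a single lattice plane parallel to
it. Hartman and Perdok~\cite{HP} gave the rule that a face is flat when
it contains two non-parallel chains of strong bonds. Both criteria look
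at the bonds inside the plane only. Is this justified when the bonds
leaving the plane are far stronger, as they are for planes of high index?

Rigorous results concern special directions. Dobrushin~\cite{Dob} proved
that coordinate interfaces of the nearest-neighbor model are rigid at low
temperature. Van Beijeren~\cite{vB} proved rigidity below the critical
temperature of a plane. The corresponding facets were obtained by
Bricmont, El Mellouki and Fr\"ohlich~\cite{BEF}, and their shape by
Miracle-Sol\'e~\cite{MS}. The correlation inequalities of~\cite{vB,BEF}
need a mirror symmetry in the plane of the interface, which the cubic
lattice has for only finitely many orientations. Contour expansions
dispense with the symmetry and have been carried out for short-range
models~\cite{DMN,HKZ}, but they need control of all the excitations of
the interface. Recent progress for nearest-neighbor models includes the
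absence of roughening in dimensions $d\ge4$~\cite{JL}, Gaussian
fluctuations of tilted interfaces in dimension three~\cite{LL}, and the
localization of height functions whose slope vanishes in two coordinate
directions~\cite{AGP}. For long-range models, plane-like interfaces in
arbitrary directions have been constructed at zero
temperature~\cite{CDV}. To our knowledge, no ferromagnet was known to
have an unbounded number of facets at positive temperatures.

We prove Landau's prediction. We deduce it from a criterion that confirms
the rule of Hartman and Perdok for every ferromagnetic pair interaction
with a finite first moment. The criterion is explicit and, like the
classical ones, it involves only bonds inside the plane.

\subsection{The equilibrium crystal}

Throughout the paper, $J\colon\Z^3\to[0,\infty)$ satisfies
\begin{equation}\label{eq:J}
  J(0)=0,\qquad J(x)=J(-x),\qquad \sum_x |x|\,J(x)<\infty .
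\end{equation}
The van der Waals interaction is $J(x)=|x|^{-6}$. The formal Hamiltonian
is $-\sum_{\{x,y\}}J(x-y)\sigma_x\sigma_y$, where
$\sigma\in\{-1,1\}^{\Z^3}$. At inverse temperature $\beta$ we write
$K=2\beta J$. For a finite set $\Lambda\subset\Z^3$ and a configuration
$\eta$, let
\[
  E_\Lambda(\sigma)=\sum_{\{x,y\}\cap\Lambda\ne\emptyset}
  K(x-y)\,\mathbf 1\{\sigma_x\ne\sigma_y\},
  \qquad
  Z_\Lambda^\eta=\sum_{\sigma=\eta\text{ off }\Lambda}e^{-E_\Lambda(\sigma)} .
\]
Let $\mu_\Lambda^\eta$ be the corresponding probability measure. The
superscript $+$ stands for $\eta\equiv1$. A bounded subset of $\R^3$,
when used as a volume, is identified with its set of lattice points.

For a unit vector $n$, let $\eta^n$ equal $1$ on $\{x\cdot n\le0\}$ and
$-1$ elsewhere. An \emph{$n$-cube} is a closed cube that is centered at a
lattice point and has a face orthogonal to $n$.

\begin{defn}[Surface tension]
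The \emph{surface tension} in direction $n$ is
\[
  \tau_\beta(n)=\lim_{\ell\to\infty}\frac1{\beta\ell^2}
  \log\frac{Z_Q^+}{Z_Q^{\eta^n}},
\]
where $Q$ is an $n$-cube of side $\ell$ centered at the origin. We extend
it to $\R^3$ by $\tau_\beta(sn)=s\tau_\beta(n)$ for $s\ge0$. Its
zero-temperature counterpart is $\tau_\infty(p)=\sum_xJ(x)|x\cdot p|$.
\end{defn}

The next proposition is classical for interactions of finite
range~\cite{MMR}. We prove it under \eqref{eq:J} along the way.

\begin{prop}\label{prop:tau}
The limit exists, the function $\tau_\beta$ is convex, and
$0\le\tau_\beta\le\tau_\infty$.
\end{prop}

\begin{defn}[Crystal and facets]
For $0<\beta\le\infty$, the \emph{equilibrium crystal} and its
\emph{face} in direction $n$ are
\[
  W_\beta=\{x\in\R^3\colon x\cdot p\le\tau_\beta(p)\text{ for all }p\},
  \qquad
  \Fc_\beta(n)=\{x\in W_\beta\colon x\cdot n=\tau_\beta(n)\}.
\]
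A face is a \emph{facet} if it has positive area.
\end{defn}

A direction is \emph{rational} if it is parallel to a non-zero vector of
$\Z^3$. Our main result is the following.

\begin{thm}\label{thm:landau}
Suppose that $J(x)>0$ for all $x\ne0$.
\begin{enumerate}[(i)]
\item For every rational direction $n$ there is $\beta_0(n)<\infty$ such
that $\Fc_\beta(n)$ is a facet for all $\beta\ge\beta_0(n)$.
\item As $\beta\to\infty$, we have $W_\beta\to W_\infty$ and
$\Fc_\beta(n)\to\Fc_\infty(n)$ in Hausdorff distance, for every rational
$n$. The fraction of the surface area of $W_\beta$ that is covered by
facets tends to one.
\item If $J(x)\ge c_0|x|^{-\alpha}$ for all $x\ne0$, where $c_0>0$, then
$W_\beta$ has at least $c\beta^{6/\alpha}$ facets for all large $\beta$.
Here $c>0$ depends only on $c_0$ and $\alpha$.
\end{enumerate}
\end{thm}

\subsection{Strong nets}

We now return to general $J$ and state the criterion behind
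Theorem~\ref{thm:landau}.

\begin{defn}[Strong net]
A \emph{strong net} is a pair $(a,b)$ of linearly independent vectors of
$\Z^3$ with $\beta J(a)\ge1$ and $\beta J(b)\ge1$. A \emph{sheet} of the
net is a coset of $\Z a+\Z b$ in $\Z^3$. We view it as a copy of the
square lattice, in which $x$ is adjacent to $x\pm a$ and $x\pm b$.
\end{defn}

\begin{thm}\label{thm:cusp}
Let $(a_1,b_1),\dots,(a_r,b_r)$ be strong nets orthogonal to a unit
vector $n$. Suppose that no two of these $2r$ vectors are equal or
opposite, and let $S$ be the set that they form. Then for every
$\xi\perp n$,
\begin{equation}\label{eq:cusp}
  \tau_\beta(n+\xi)+\tau_\beta(n-\xi)-2\tau_\beta(n)\ \ge\
  4\sum_{e\in S}\Big(J(e)-\frac5{8\beta}\Big)|e\cdot\xi| .
\end{equation}
In particular, $\Fc_\beta(n)$ is a facet as soon as one strong net is
orthogonal to $n$.
\end{thm}

Three remarks are in order.
\begin{enumerate}[(1)]
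\item Apart from \eqref{eq:J}, nothing is assumed about the other
couplings. They may be arbitrarily strong and need not have any mirror
symmetry.
\item The square lattice with coupling $J$ is critical at
$\beta J=0.4406\ldots$. So when $J(a)=J(b)$, the facet is present up to
$0.44$ times the critical temperature of an isolated sheet.
\item With $\tau_\infty$ in place of $\tau_\beta$, the bonds parallel to
$e$ contribute exactly $4J(e)|e\cdot\xi|$ to the left side of
\eqref{eq:cusp}. This sharpness is what gives part (ii) of
Theorem~\ref{thm:landau}.
\end{enumerate}

\subsection{Rigid interfaces}

The same hypothesis has a microscopic consequence: every sheet is in a
definite phase, whatever the other sheets do. The model in a \emph{field}
$h\colon\Z^3\to\R$ is obtained by multiplying the weight of $\sigma$ by
$\exp(\sum_{x\in\Lambda}h_x\sigma_x)$. Its \emph{plus state} is the
infinite-volume limit with boundary condition $+$.

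\begin{thm}\label{thm:phase}
Let $(a,b)$ be a strong net, and let $\mu$ be the plus state in any field
that is invariant under translation by $a$ and by $b$. Then
$|\mu(\sigma_x)|\ge7/8$ for every $x\in\Z^3$.
\end{thm}

\begin{cor}\label{cor:interface}
Let $(a,b)$ be a strong net orthogonal to $n$. Then there is a Gibbs
measure $\mu$ in zero field, invariant under $\Z^3\cap n^\perp$, such
that
\[
  \mu(\sigma_x)\ge7/8\ \text{ if }x\cdot n\le0,
  \qquad
  \mu(\sigma_x)\le-7/8\ \text{ if }x\cdot n>0 .
\]
\end{cor}

So the van der Waals model has a rigid interface in each rational
direction at low enough temperature. The closest earlier result to
Theorem~\ref{thm:phase} is due to Adhikari, Gheissari and
Peled~\cite{AGP}. They show that a nearest-neighbor height function has a
dominant height on each plane spanned by two strongly coupled coordinate
directions of zero slope. Their proof builds on~\cite{SV} and uses
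reflection positivity, which is not available here.

\subsection{Proof idea}

The Peierls argument bounds the probability of a contour by flipping the
spins inside it. For a contour in a single sheet this fails, because the
flip can change the interaction with the other sheets in proportion to
the enclosed area. We instead erase many contours at once, by rearranging
spins among many configurations.

Given $\sigma^1,\dots,\sigma^N\in\{-1,1\}^V$, define the \emph{sorted}
configurations $\sigma^{(1)}\ge\dots\ge\sigma^{(N)}$ by letting
$\sigma^{(j)}_x$ be the $j$-th largest of
$\sigma^1_x,\dots,\sigma^N_x$. Sorting is far from injective. The
following extension of the four functions theorem~\cite{AD} says that it
may nevertheless be used to compare sums.

\begin{thm}[Rinott--Saks~\cite{RS}, Aharoni--Keich~\cite{AK}]
\label{thm:2N}
Let $V$ be finite, and let $f_1,\dots,f_N$ and $g_1,\dots,g_N$ be
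non-negative functions on $\{-1,1\}^V$. If
$\prod_if_i(\sigma^i)\le\prod_ig_i(\sigma^{(i)})$ for all
$\sigma^1,\dots,\sigma^N$, then
$\prod_i\sum_\sigma f_i(\sigma)\le\prod_i\sum_\sigma g_i(\sigma)$.
\end{thm}

To see how this helps, suppose that the boundary conditions are periodic,
so that a sheet is a torus with $N$ sites. Let $\gamma$ be a closed
contour in the sheet, and let $K(\gamma)$ be the total coupling of the
bonds that it crosses. Take $N$ configurations, one containing each
translate of $\gamma$. As $\gamma$ is closed, its translates force a
given bond to read $(+,-)$ exactly as often as they force it to read
$(-,+)$. Sorting cancels these disagreements in pairs. It does not raise
the energy of any other bond, and it preserves the total spin at each
site. The energy therefore drops by at least $NK(\gamma)$, and
Theorem~\ref{thm:2N} gives
\[
  \mu(\gamma\text{ is a contour})^N\le e^{-NK(\gamma)} .
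\]
This is the usual Peierls bound, with no loss from the other bonds or
from the field.

To obtain a facet, we estimate in two ways the probability that a flat
interface grows a macroscopic bump. Correlation inequalities bound it
from below in terms of the surface tension of the sides of the bump. On
the other hand, the bump creates a long contour in every sheet that it
meets, so sorting bounds the probability from above. Comparing the two
bounds gives \eqref{eq:cusp}.

Comparing a configuration with its translates by taking maxima and minima
is a familiar device for ground states~\cite{CL,CDV}. Rearrangements of
two copies at positive temperature are central to Sheffield's theory of
random surfaces~\cite{She}, and Ruozzi~\cite{Ruo} applied
Theorem~\ref{thm:2N} to partition functions of graph covers. Here the
theorem takes the place of the chessboard estimate~\cite{FILS}.

\subsection{Readers' guide}

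In Section~\ref{sec:prel} we prove the sorting inequality and construct
the surface tension. Section~\ref{sec:sheets} treats
Theorem~\ref{thm:phase} and its corollary. Theorem~\ref{thm:cusp} is
proved in Section~\ref{sec:facets}, and Theorem~\ref{thm:landau} is
derived from it in Section~\ref{sec:landau}. We close with some open
questions in Section~\ref{sec:sum}.

\section{Preliminaries}\label{sec:prel}

For $X,Y\subseteq\Z^3$, write $K(X,Y)=\sum_{x\in X,\,y\in Y}K(x-y)$. A
\emph{directed bond} is an ordered pair $(x,y)$ of distinct sites, and
its \emph{direction} is $y-x$. It is \emph{broken} if $\sigma_x=1$ and
$\sigma_y=-1$. For a finite set $\Gamma$ of directed bonds, let
$B(\Gamma)$ be the event that all of them are broken, and let
$K(\Gamma)=\sum_{(x,y)\in\Gamma}K(x-y)$.

We use three standard facts about summable ferromagnetic pair
interactions.
\begin{enumerate}[(F1)]
\item (FKG inequality~\cite{FKG}; see also~\cite{FV}.) In any field, the
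measures with boundary condition $+$ are positively associated, and they
decrease stochastically to the plus state as the volume grows. The plus
state is an extremal Gibbs measure, so the covariance of $\sigma_x$ and
$\sigma_y$ tends to zero as $y\to\infty$. It is increasing in the field,
and translating the field translates the state.
\item (Griffiths' inequalities~\cite{Gin}.) In zero field,
$Z_\Lambda^\eta\le Z_\Lambda^+$, and
$|\mu_\Lambda^\eta(\prod_{x\in X}\sigma_x)|\le
\mu_\Lambda^+(\prod_{x\in X}\sigma_x)$ for every $X\subseteq\Lambda$.
\item (\cite{LM,Rue}.) In a constant non-zero field, the Gibbs measure is
unique.
\end{enumerate}

\subsection{Sorting}

\begin{lemma}[sorting]\label{lem:sort}
Let $\mu$ be the measure in a finite volume $\Lambda$, with any boundary
condition and any field. Let $\Gamma_1,\dots,\Gamma_N$ be sets of
directed bonds with both ends in $\Lambda$, and let $w_1,\dots,w_N>0$.
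Put $m(x,y)=\sum_{i\colon(x,y)\in\Gamma_i}w_i$. Then
\begin{equation}\label{eq:sort}
  \sum_iw_i\log\mu(B(\Gamma_i))\le
  -\sum_{(x,y)}K(x-y)\min\{m(x,y),m(y,x)\},
\end{equation}
where the last sum is over ordered pairs. The same holds for the plus
state in any field and any finite sets $\Gamma_i$.
\end{lemma}

\begin{proof}
Suppose first that all $w_i=1$, and denote the right side of
\eqref{eq:sort} by $-M$. Let $\sigma^i\in B(\Gamma_i)$ for each $i$. Fix
two sites $x,y$. Let $u$ be the number of $i$ for which $(x,y)$ is broken
in $\sigma^i$, and let $u'$ be the number for which $(y,x)$ is broken.
Then $u\ge m(x,y)$ and $u'\ge m(y,x)$.

Before sorting, the spins at $x$ and $y$ disagree in $u+u'$
configurations. The number of plus spins at $x$ minus the number at $y$
is $u-u'$, so after sorting they disagree in $|u-u'|$ configurations. The
difference is $2\min\{u,u'\}$. Sorting changes neither the boundary
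condition nor the sum of the field terms. Hence
\[
  \prod_i\mu(\sigma^i)\le e^{-M}\prod_i\mu(\sigma^{(i)}) .
\]
Now apply Theorem~\ref{thm:2N} with $f_i=\mathbf 1_{B(\Gamma_i)}\,\mu$
and $g_i=e^{-M/N}\mu$.

Integer weights follow by repeating sets, and general weights by
homogeneity and continuity. The events $B(\Gamma_i)$ are local, so the
inequality passes to the plus state.
\end{proof}

\subsection{Comparing volumes}

In the rest of this section the field is zero. Define
\[
  F(\Lambda,\eta)=\log\frac{Z_\Lambda^+}{Z_\Lambda^\eta},
  \qquad
  G(\Lambda,\eta)=E_\Lambda(\eta)-F(\Lambda,\eta)
  =\log\frac{\mu_\Lambda^+(\sigma\equiv1)}{\mu_\Lambda^\eta(\sigma=\eta)} .
\]
Note that $F(\Lambda,\eta)$ depends only on the values of $\eta$ outside
$\Lambda$. One may think of $G$ as the free energy gained by letting the
interfaces of $\eta$ fluctuate inside $\Lambda$.

\begin{lemma}\label{lem:G}
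Let $\Delta\subseteq\Lambda$ be finite, and let $\eta$ be a
configuration.
\begin{enumerate}[(i)]
\item $0\le G(\Delta,\eta)\le G(\Lambda,\eta)\le E_\Lambda(\eta)$.
\item If $B$ is the event that the spins on a finite set $V$ take
prescribed values, then
\[
  \mu_\Lambda^\eta(B)\ \ge\ \mu_\Lambda^+(\sigma=1\text{ on }V)\;
  e^{G(\Delta,\eta)-G(\Lambda,\eta)}\;\mu_\Delta^\eta(B).
\]
\item Let $\Delta'$ be finite and disjoint from $\Delta$. Then
\[
  |G(\Delta\cup\Delta',\eta)-G(\Delta,\eta)-G(\Delta',\eta)|
  \le4K(\Delta,\Delta').
\]
Moreover, $\mu^\eta_{\Delta\cup\Delta'}(B)\ge
e^{-4K(\Delta,\Delta')}\mu_\Delta^\eta(B)$ for every event $B$ that does
not depend on the spins in $\Delta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conditioning on the spins in a finite set $V$ gives
\begin{equation}\label{eq:cond}
  \frac{\mu_\Lambda^\eta(\sigma=\eta\text{ on }V)}
       {\mu_\Lambda^+(\sigma=1\text{ on }V)}
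  =e^{G(\Lambda\setminus V,\eta)-G(\Lambda,\eta)} .
\end{equation}

(i) The indicator in the numerator is
$\prod_{x\in V}(1+\eta_x\sigma_x)/2$. Expanding the product and using
(F2) shows that the ratio in \eqref{eq:cond} is at most one. So $G$
increases with the volume. It vanishes for the empty volume, and
$F\ge0$ by (F2).

(ii) We may assume that $\mu_\Delta^\eta(B)>0$, so that some
$\zeta\in B$ agrees with $\eta$ off $\Delta$. Replacing $\eta$ by $\zeta$
changes neither of the two measures. It also preserves
$G(\Lambda,\eta)-G(\Delta,\eta)$, since $E_\Lambda-E_\Delta$ involves
only bonds disjoint from $\Delta$. We may thus assume that
$B=\{\sigma=\eta\text{ on }V\}$. By \eqref{eq:cond} for $\Delta$, and by
(i),
\[
  \mu_\Delta^\eta(B)\le e^{G(\Delta\setminus V,\eta)-G(\Delta,\eta)}
  \le e^{G(\Lambda\setminus V,\eta)-G(\Delta,\eta)} .
\]
Combining this with \eqref{eq:cond} for $\Lambda$ proves (ii).

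(iii) Flipping the spins of $\eta$ on a finite set $X$ changes the energy
by $D_\eta(X)=\sum_{x\in X,\,y\notin X}K(x-y)\eta_x\eta_y$. Under
$\mu_\Delta^\eta$, the set of flipped spins has law proportional to
$e^{-D_\eta(X)}$, and
\[
  e^{G(\Delta,\eta)}=\sum_{X\subseteq\Delta}e^{-D_\eta(X)}\Big/
  \sum_{X\subseteq\Delta}e^{-D_+(X)} .
\]
For $X\subseteq\Delta$ and $X'\subseteq\Delta'$ we have
$|D_\eta(X\cup X')-D_\eta(X)-D_\eta(X')|\le2K(\Delta,\Delta')$, and the
same holds for $D_+$. Both assertions follow.
\end{proof}

\subsection{Surface tension}

For an $n$-cube $Q$ of side $\ell$, let $Q^*$ be its dilate about its
center with side $\ell+2\sqrt\ell$. We say that $Q$ is \emph{adapted} to
$\eta$ if, within $Q^*$, the plus spins of $\eta$ are exactly those in a
half-space $\{x\cdot n\le s\}$ whose boundary passes within distance $1$
of the center.

Given such a cube $Q$ and a plane orthogonal to $n$, take a square grid
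in the plane, parallel to the edges of $Q$, with mesh
$\ell+2\sqrt\ell+2$. For each grid point, center a translate of $Q$ at a
nearest lattice point. We call these cubes a \emph{paving} of the plane.
Their dilates are pairwise disjoint. For any finite family of cubes $Q_i$
with disjoint dilates, Lemma~\ref{lem:G}(iii) gives
\begin{equation}\label{eq:add}
  \Big|G\Big(\bigcup_iQ_i,\eta\Big)-\sum_iG(Q_i,\eta)\Big|
  \le4\sum_iK(Q_i,\Z^3\setminus Q_i^*) .
\end{equation}

\begin{lemma}[adapted cubes]\label{lem:cube}
For every unit vector $n$ there is a number
$g(n)\in[0,\beta\tau_\infty(n)]$ with the following property. As
$\ell\to\infty$, uniformly over configurations $\eta$ and $n$-cubes $Q$
of side $\ell$ adapted to $\eta$,
\begin{enumerate}[(a)]
\item $K(Q,\Z^3\setminus Q^*)=o(\ell^2)$,
\item $E_Q(\eta)=\beta\tau_\infty(n)\ell^2+o(\ell^2)$,
\item $G(Q,\eta)=g(n)\ell^2+o(\ell^2)$.
\end{enumerate}
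\end{lemma}

\begin{proof}
(a) At most $C|x|\ell^2$ sites $y\in Q$ have $y+x\notin Q$. The left side
is therefore at most $C\ell^2\sum_{|x|\ge\sqrt\ell}|x|K(x)$, which is
$o(\ell^2)$ by \eqref{eq:J}.

(b) By (a), we may assume that the plus spins of $\eta$ form a half-space
in all of $\Z^3$. Fix $x$. If $x\cdot n\ne0$, then each orbit $y+\Z x$
contains exactly one bond $\{y',y'+x\}$ with unequal spins. These orbits
cross the boundary plane in a periodic pattern, with $|x\cdot n|$ orbits
per unit area. If $x\cdot n=0$, there are no such bonds. In both cases
the number of such bonds meeting $Q$ is $|x\cdot n|\ell^2+O(\ell)$, with
a constant depending on $x$ and $n$. This number is also at most
$C|x|\ell^2$, because the ends of each such bond are within distance
$|x|$ of the plane. Multiply by $K(x)/2$, sum over $x$, and use dominated
convergence.

(c) Suppose that $Q$ is adapted to both $\eta$ and $\eta'$. These differ
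at only $O(\ell^{3/2})$ sites of $Q^*\setminus Q$. With (a), this gives
$F(Q,\eta)-F(Q,\eta')=o(\ell^2)$, and by (b) the same is true for $G$. By
translation invariance, it is thus enough to treat $\eta=\eta^n$ and
cubes centered at the origin.

Let $g(n)$ be the upper limit of $G(Q,\eta^n)/\ell^2$ over these cubes.
It lies in $[0,\beta\tau_\infty(n)]$ by Lemma~\ref{lem:G}(i) and (b).
Given $\eps>0$, choose a cube $Q$ of large side $\ell$ with
$G(Q,\eta^n)\ge(g(n)-\eps)\ell^2$, and pave $n^\perp$ with translates of
$Q$. If $\ell$ is large enough, then each of them has
$G\ge(g(n)-2\eps)\ell^2$ and contributes at most $\eps\ell^2$ to the
right side of \eqref{eq:add}. An $n$-cube $Q'$ of side $L\to\infty$,
centered at the origin, contains $(1+o(1))L^2/(\ell+2\sqrt\ell+2)^2$
cubes of the paving. By Lemma~\ref{lem:G}(i) and \eqref{eq:add},
\[
  \liminf_{L\to\infty}\frac{G(Q',\eta^n)}{L^2}\ge
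  \frac{(g(n)-3\eps)\,\ell^2}{(\ell+2\sqrt\ell+2)^2} .
\]
Let $\ell\to\infty$ and then $\eps\to0$.
\end{proof}

Since $F=E-G$, the surface tension exists and
\begin{equation}\label{eq:tau}
  \beta\tau_\beta(n)=\beta\tau_\infty(n)-g(n) .
\end{equation}
This proves Proposition~\ref{prop:tau} except for convexity, which is
shown in Section~\ref{sec:caps}.

\section{Sheets and interfaces}\label{sec:sheets}

Let $(a,b)$ and $\mu$ be as in Theorem~\ref{thm:phase}, so that
$K(a),K(b)\ge2$. Fix a sheet, identify it with $\Z^2$, and denote its
origin by $o$. In this section all bonds are bonds of this sheet.

\subsection{Contours}

Draw the dual edge of each broken bond $(x,y)$, oriented with $x$ on its
left. At every dual vertex the numbers of incoming and outgoing edges are
equal. When there are two of each, we continue each incoming edge by
turning left. This rule commutes with translations, and it partitions the
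broken bonds into \emph{contours}. Each contour is a closed or a doubly
infinite walk with no repeated edge. A given bond has three possible
successors.

Let $\#_e(\Gamma)$ be the number of bonds of $\Gamma$ with direction $e$.
Call a weighted family $(\Gamma_i,w_i)$ \emph{balanced} if
$\sum_iw_i\#_e(\Gamma_i)=\sum_iw_i\#_{-e}(\Gamma_i)$ for $e=a$ and for
$e=b$. For example, a single closed contour is balanced.

\begin{lemma}[Peierls bound]\label{lem:peierls}
Every finite balanced family of finite sets satisfies
\[
  \sum_iw_i\log\mu(B(\Gamma_i))\le-\sum_iw_iK(\Gamma_i) .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:sort} to the sets $\Gamma_i+ja+kb$ with
$1\le j,k\le R$, giving each translate of $\Gamma_i$ the weight $w_i$. By
invariance, the left side of \eqref{eq:sort} is
$R^2\sum_iw_i\log\mu(B(\Gamma_i))$. For each $e\in\{\pm a,\pm b\}$, there
are $R^2-O(R)$ sites $x$ at which
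\[
  m(x,x+e)=\sum_iw_i\#_e(\Gamma_i)=m(x+e,x) .
\]
So the right side is at most $-(R^2-O(R))\sum_iw_iK(\Gamma_i)$. Divide by
$R^2$ and let $R\to\infty$.
\end{proof}

A piece of an infinite contour need not be balanced. However, such pieces
are balanced on average, and this is enough.

\begin{claim}\label{cl:finite}
Almost surely, all contours are closed.
\end{claim}

\begin{proof}
For $e\in\{\pm a,\pm b\}$, let $\pi(e)$ be the probability that
$(o,o+e)$ belongs to an infinite contour. We first show that
$\pi(e)=\pi(-e)$. By invariance, the probabilities that $(o,o+e)$ and
$(o,o-e)$ are broken differ by
$\mu(\sigma_o=1)-\mu(\sigma_{o+e}=1)=0$. The probability that $(o,o+e)$
belongs to a closed contour is
$\sum_\gamma\#_e(\gamma)\,\mu(\gamma\text{ is a contour})$, where
$\gamma$ runs over closed contours modulo translations. This is also
unchanged when $e$ is replaced by $-e$. Subtracting gives
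$\pi(e)=\pi(-e)$.

Suppose that $p=\sum_e\pi(e)$ is positive, and fix $s\ge1$. Let $\gamma$
be a sequence of $s$ directed bonds, the first of which starts at $o$.
Let $w(\gamma)$ be the probability that these are consecutive bonds of an
infinite contour. At most $4\cdot3^{s-1}$ sequences have positive weight,
their weights add up to $p$, and $w(\gamma)\le\mu(B(\gamma))$.

For each $j\le s$, the sequences whose $j$-th bond has direction $e$ have
total weight $\pi(e)$. To see this, translate each of them so that its
$j$-th bond starts at $o$. The resulting events partition the event that
defines $\pi(e)$. Hence the family $(\gamma,w(\gamma))$ is balanced. By
Jensen's inequality and Lemma~\ref{lem:peierls},
\[
  p\log\frac p{4\cdot3^{s-1}}\le\sum_\gamma w(\gamma)\log w(\gamma)
  \le\sum_\gamma w(\gamma)\log\mu(B(\gamma))\le-2sp .
\]
As $\log3<2$, this is false for large $s$.
\end{proof}

\subsection{The phase of a sheet}

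\begin{proof}[Proof of Theorem~\ref{thm:phase}]
Let $x$ and $y$ lie in the sheet, and suppose that
$\sigma_x\ne\sigma_y$. The signed number of crossings between a path from
$x$ to $y$ and the contours is then $\pm1$. By Claim~\ref{cl:finite},
some closed contour has non-zero winding number around $x$ or around $y$.

A contour of length $s$ that winds around $x$ crosses one of the first
$s/2$ bonds of the ray from $x$ in direction $a$, in one of two senses.
So there are at most $s3^{s-1}$ such contours. By
Lemma~\ref{lem:peierls}, each occurs with probability at most
$\exp(-2s)$. With $q=9\exp(-4)<0.165$, we obtain
\[
  \mu(\sigma_x\ne\sigma_y)\le2\sum_{s=4,6,\dots}s3^{s-1}\exp(-2s)
  =\frac43\Big(\frac q{(1-q)^2}-q\Big)<\frac1{10} .
\]
Thus $\mu(\sigma_x\sigma_y)\ge4/5$. Letting $y\to\infty$ in the sheet and
using (F1), we get $\mu(\sigma_x)^2\ge4/5>(7/8)^2$.
\end{proof}

In zero field the plus state has non-negative magnetization. So if a
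strong net exists, Theorem~\ref{thm:phase} and (F1) give
\begin{equation}\label{eq:rho}
  \mu_\Lambda^+(\sigma=1\text{ on }V)\ge(15/16)^{|V|}
\end{equation}
for all finite $\Lambda$ and $V$.

\begin{proof}[Proof of Corollary~\ref{cor:interface}]
Let $\nu\in\Z^3$ be the primitive vector in direction $n$. For
$0<\eps<1$, let $\mu_\eps$ be the plus state in the field
$h_x=-\eps\,x\cdot\nu$. By (F1), this measure is invariant under
$\Z^3\cap n^\perp$, and $\mu_\eps(\sigma_x)$ is a non-increasing function
of the integer $x\cdot\nu$. It has the sign of $h_x$ whenever
$|h_x|>\sum_yK(y)$. By Theorem~\ref{thm:phase}, there is an integer
$z_\eps$ such that $\mu_\eps(\sigma_x)\ge7/8$ for $x\cdot\nu\le z_\eps$
and $\mu_\eps(\sigma_x)\le-7/8$ for $x\cdot\nu>z_\eps$. Moreover,
$|\eps z_\eps|\le1+\sum_yK(y)$.

Translate $\mu_\eps$ so that the plane $x\cdot\nu=z_\eps$ passes through
the origin. The field becomes $-\eps z_\eps-\eps\,x\cdot\nu$. Along a
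suitable sequence $\eps\to0$, this field converges pointwise to a
constant $h_*$, and the translated measures converge weakly to a Gibbs
measure $\mu$ in the field $h_*$. The measure $\mu$ has the required
invariance and satisfies the required inequalities. In particular, it is
not invariant under all translations, so $h_*=0$ by (F3).
\end{proof}

\section{Facets}\label{sec:facets}

We now prove Theorem~\ref{thm:cusp}. In Section~\ref{sec:caps} we reduce
it to a statement about a bump on a flat interface.
Section~\ref{sec:cost} expresses the cost of the bump through the surface
tension. Section~\ref{sec:steps} describes the contours that the bump
creates, and Section~\ref{sec:bound} bounds their probability.

\subsection{Caps}\label{sec:caps}

Let $n$ and $S$ be as in Theorem~\ref{thm:cusp}. We allow $S$ to be
empty, in which case $n$ is an arbitrary unit vector. A \emph{cap} is a
three-dimensional convex polytope $P\subset\{x\cdot n\ge0\}$ with a
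two-dimensional face $P_0$ in $n^\perp$. Let $P_1,\dots,P_k$ be its other
two-dimensional faces, with outer unit normals $n_1,\dots,n_k$, and write
$|P_i|$ for the area. For a positively homogeneous function $\phi$ on
$\R^3$, put
\[
  \Phi(\phi)=\sum_{i=1}^k|P_i|\,\phi(n_i)-|P_0|\,\phi(n) .
\]

\begin{prop}\label{prop:cap}
Let $\psi(p)=\sum_{e\in S}(K(e)-5/4)\,|e\cdot p|$. For every cap,
$\beta\Phi(\tau_\beta)\ge\Phi(\psi)$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:tau} and
Theorem~\ref{thm:cusp}]
Let $p$ and $q$ be linearly independent, with $p+q$ a positive multiple
of $n$. In their span there is a triangle whose sides have lengths
$|p|,|q|,|p+q|$ and outer normals along $p,q,-(p+q)$. The right prism of
length $R$ over this triangle, suitably translated, is a cap. For this
cap, $\Phi(\phi)/R\to\phi(p)+\phi(q)-\phi(p+q)$ as $R\to\infty$. Since
$\psi(n)=0$, Proposition~\ref{prop:cap} gives
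\[
  \beta\big(\tau_\beta(p)+\tau_\beta(q)-\tau_\beta(p+q)\big)
  \ge\psi(p)+\psi(q) .
\]
With $S$ empty, this shows that $\tau_\beta$ is subadditive on
independent pairs. For dependent pairs, subadditivity follows from
$\tau_\beta\ge0$. So $\tau_\beta$ is convex. With $p=n+\xi$ and
$q=n-\xi$, we get \eqref{eq:cusp}.

By convexity, $\tau_\beta$ is the support function of $W_\beta$. The
support function of $\Fc_\beta(n)$ is then the directional derivative of
$\tau_\beta$ at $n$ \cite[Theorem~1.7.2]{Sch}. Replace $\xi$ by $s\xi$ in
\eqref{eq:cusp}, divide by $s$, and let $s\downarrow0$. This bounds the
width of the face:
\begin{equation}\label{eq:width}
  \omega_\beta(n,\xi):=\max_{x,y\in\Fc_\beta(n)}(x-y)\cdot\xi
  \ \ge\ 4\sum_{e\in S}\Big(J(e)-\frac5{8\beta}\Big)|e\cdot\xi|
  \qquad(\xi\perp n).
\end{equation}
If $S$ contains a strong net, the right side is positive for every
non-zero $\xi\perp n$. A planar convex set with positive width in every
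direction has positive area.
\end{proof}

\subsection{The cost of a cap}\label{sec:cost}

Fix a cap $P$, and choose $D$ so that $P$ lies within distance $D-1$ of
the origin. Let $N>D$ be a constant, to be chosen later. We let
$t\to\infty$ with everything else fixed, and set $\ell=\sqrt t$. Let
$\Lambda$ be an $n$-cube of side $4Nt$ centered at the origin, and let
\[
  U=\{v\in\Z^3\cap n^\perp\colon|v|\le Nt\} .
\]
For each $v\in U$, the cube $\Lambda-v$ contains the ball of radius $Dt$
about the origin.

Let $\eta$ equal $1$ on $A=\{x\cdot n\le0\}\cup tP$ and $-1$ elsewhere.
The boundary of $A$ consists of the \emph{upper faces} $tP_1,\dots,tP_k$
and the \emph{ground}, which is the closure of $n^\perp\setminus tP_0$.
Pave the plane of each of these $k+1$ pieces with cubes of side $\ell$.
Keep a cube only if its grid point lies in the piece and is at distance
at least $3\ell$ from all the other pieces. For large $t$, the dilate of
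each cube lies within distance $\ell$ of its grid point. So the cubes
that we keep are adapted to $\eta$, and their dilates are pairwise
disjoint.

Let $\Delta$ be the union of the cubes on the upper faces. For $v\in U$,
let $\Delta_v$ be the union of the cubes on the ground that are contained
in $\Lambda-v$.

\begin{lemma}\label{lem:cost}
Uniformly in $v\in U$, we have $K(\Delta,\Delta_v)=o(t^2)$ and
\[
  G(\Lambda-v,\eta)-G(\Delta\cup\Delta_v,\eta)
  =\beta\Phi(\tau_\beta)\,t^2+o(t^2) .
\]
\end{lemma}

\begin{proof}
There are $O(t^2/\ell^2)$ cubes, so the first assertion follows from
Lemma~\ref{lem:cube}(a).

For the second, put $n_0=n$. The parts of the pieces inside $\Lambda-v$
have areas $\alpha_0=(16N^2-|P_0|)t^2$ and $\alpha_i=|P_i|t^2$ for
$i\ge1$. The $i$-th of them carries $(1+o(1))\alpha_i/\ell^2$ cubes. By
\eqref{eq:add} and Lemma~\ref{lem:cube},
\[
  G(\Delta\cup\Delta_v,\eta)=\sum_{i=0}^k\alpha_i\,g(n_i)+o(t^2) .
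\]
Next, count the bonds $\{y,y+x\}$ that meet $\Lambda-v$ and have unequal
spins in $\eta$, as in the proof of Lemma~\ref{lem:cube}(b). For fixed
$x$ their number is $\sum_i\alpha_i|x\cdot n_i|+O(t)$, where the error
includes the bonds near the edges of $tP$. For all $x$ it is at most
$C|x|t^2$. Hence
\[
  E_{\Lambda-v}(\eta)=\beta\sum_{i=0}^k\alpha_i\,\tau_\infty(n_i)+o(t^2) .
\]
Finally, $\eta$ agrees with $\eta^n$ off $\Lambda-v$, and $\eta^n$ is
invariant under translation by $v$. Therefore
\[
  F(\Lambda-v,\eta)=F(\Lambda,\eta^n)=16N^2t^2\beta\tau_\beta(n)+o(t^2) .
\]
The lemma follows from these three estimates and \eqref{eq:tau}.
\end{proof}

By Lemma~\ref{lem:G}(i), we conclude that $\Phi(\tau_\beta)\ge0$. This is
Proposition~\ref{prop:cap} for empty $S$. From now on $S$ is non-empty,
so $n$ is rational and \eqref{eq:rho} is available.

\subsection{Constructing the contours}\label{sec:steps}

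Consider the measure $\mu_\Delta^\eta$, in which only spins near the
upper faces are free. Let the \emph{core} be the set of points of $tP$ at
distance at least $2\ell$ from the boundary of $tP$. It is convex. Call a
sheet of one of the nets $(a_j,b_j)$ \emph{relevant} if it has a site in
the core. Sheets of different nets are regarded as different, and they
have no bonds in common. There are $O(t)$ relevant sheets.

Take a configuration that agrees with $\eta$ off $\Delta$, and a relevant
sheet $\Sigma$. Any two sites of $\Sigma$ in the core are joined by a
path of $\Sigma$ that stays within a bounded distance of the segment
between them. For large $t$, this path lies in $tP\setminus\Delta$. So
all the sites of $\Sigma$ in the core belong to one plus cluster of
$\Sigma$. This cluster lies within distance $\ell$ of $tP$, because
$\Sigma$ is above the ground.

Let $\gamma_\Sigma$ be the set of directed bonds from this cluster to the
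infinite component of its complement in $\Sigma$. These bonds are broken,
and their dual edges form a simple cycle around the cluster. Let
$\Gamma$ be the union of the sets $\gamma_\Sigma$ over all relevant
sheets, and let $\Gc$ be the family of all sets $\Gamma$ that arise in
this way. By construction,
\begin{equation}\label{eq:cover}
  \sum_{\Gamma\in\Gc}\mu_\Delta^\eta(B(\Gamma))\ge1 .
\end{equation}

\begin{claim}\label{cl:steps}
For large $t$, the following hold uniformly in $\Gamma\in\Gc$.
\begin{enumerate}[(i)]
\item Every end $x$ of a bond of $\Gamma$ satisfies $|x|\le Dt$ and
$x\cdot n\ge2\ell$.
\item For each $e\in S$, every plane orthogonal to $n$ contains as many
bonds of $\Gamma$ with direction $e$ as with direction $-e$.
\item $K(\Gamma)-\frac54|\Gamma|\ge\Phi(\psi)\,t^2-o(t^2)$.
\end{enumerate}
Moreover, $\sum_{\Gamma\in\Gc}\theta^{|\Gamma|}\le\exp(O(t))$ for every
fixed $0<\theta<1/3$.
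\end{claim}

\begin{proof}
Part (i) is clear from the construction, and (ii) holds because each
$\gamma_\Sigma$ is a cycle.

For (iii), fix $e\in S$. The projection of $P$ along $e$ has area
$\sum_{i\ge1}|P_i||e\cdot n_i|/(2|e|)$. There are $|e|$ orbits $y+\Z e$
per unit area of $e^\perp$. As the core, scaled by $1/t$, converges to
$P$, the number of orbits with a site in the core is
$\frac12t^2\sum_{i\ge1}|P_i||e\cdot n_i|+o(t^2)$. Each such orbit lies in
a relevant sheet $\Sigma$ of the net that contains $e$, and it crosses
$\gamma_\Sigma$ at least twice. Thus
\[
  \#_e(\Gamma)+\#_{-e}(\Gamma)\ge
  t^2\sum_{i\ge1}|P_i||e\cdot n_i|-o(t^2) .
\]
Multiply by the positive number $K(e)-5/4$ and sum over $e\in S$.

Finally, each $\gamma_\Sigma$ surrounds a fixed site of $\Sigma$, and at
most $s3^s$ cycles of length $s$ do so. Hence
$\sum_\Gamma\theta^{|\Gamma|}$ is at most a product of $O(t)$ factors,
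each equal to $\sum_ss(3\theta)^s<\infty$.
\end{proof}

\subsection{Bounding the probability of the contours}\label{sec:bound}

\begin{proof}[Proof of Proposition~\ref{prop:cap}]
We have $3(16/15)^2<3.42<\exp(5/4)$. So we can fix $\eps>0$ such that
\[
  \theta:=(16/15)^2\exp\Big(\eps\max_{e\in S}K(e)-\frac54\Big)<\frac13 .
\]
Choose $N$ so that $(1-D/N)^2>1-\eps$. Let
$\mu=\mu_\Lambda^{\eta^n}$ and $\Gamma\in\Gc$. We estimate the
probabilities $\mu(B(\Gamma+v))$, $v\in U$, from both sides.

\medskip\noindent
{\bf Lower bound.} By translation,
$\mu(B(\Gamma+v))=\mu^\eta_{\Lambda-v}(B(\Gamma))$. The event $B(\Gamma)$
prescribes at most $2|\Gamma|$ spins. By Claim~\ref{cl:steps}(i), none of
them is in $\Delta_v$. Apply Lemma~\ref{lem:G}(ii) to the volumes
$\Delta\cup\Delta_v\subseteq\Lambda-v$, and then Lemma~\ref{lem:G}(iii)
to remove $\Delta_v$. With \eqref{eq:rho} and Lemma~\ref{lem:cost}, this
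gives
\begin{equation}\label{eq:lower}
  \mu(B(\Gamma+v))\ge(15/16)^{2|\Gamma|}
  \exp\big(-\beta\Phi(\tau_\beta)t^2-o(t^2)\big)\,
  \mu_\Delta^\eta(B(\Gamma))
\end{equation}
for every $v\in U$. The error term is uniform in $v$ and $\Gamma$.

\medskip\noindent
{\bf Upper bound.} All the sets $\Gamma+v$, $v\in U$, lie in $\Lambda$.
Apply Lemma~\ref{lem:sort} to them, with unit weights. Let $\Pi$ be a
plane orthogonal to $n$ that meets $\Z^3$. Call a site $x\in\Pi$
\emph{central} if it is within distance $(N-D)t$ of the axis $\R n$. For
large $t$, every such plane has at least $(1-\eps)|U|$ central sites, by
the choice of $N$.

If $x\in\Pi$ is central and $y\in\Pi$ is an end of a bond of $\Gamma$,
then $x-y\in U$. So for $e\in S\cup(-S)$, the multiplicity $m(x,x+e)$
equals the number of bonds of $\Gamma$ in $\Pi$ with direction $e$.
Likewise, $m(x+e,x)$ equals the number with direction $-e$. These two
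numbers agree by Claim~\ref{cl:steps}(ii). Summing over planes, central
sites and directions, we see that the right side of \eqref{eq:sort} is at
most $-(1-\eps)|U|K(\Gamma)$. Consequently, some $v\in U$ satisfies
\begin{equation}\label{eq:upper}
  \mu(B(\Gamma+v))\le\exp\big(-(1-\eps)K(\Gamma)\big) .
\end{equation}

\medskip
We combine \eqref{eq:lower} and \eqref{eq:upper}, and then use
Claim~\ref{cl:steps}(iii):
\begin{align*}
  \mu_\Delta^\eta(B(\Gamma))
  &\le\theta^{|\Gamma|}
  \exp\big(\beta\Phi(\tau_\beta)t^2-K(\Gamma)+\tfrac54|\Gamma|+o(t^2)\big)\\
  &\le\theta^{|\Gamma|}
  \exp\big((\beta\Phi(\tau_\beta)-\Phi(\psi))\,t^2+o(t^2)\big).
\end{align*}
Sum over $\Gamma\in\Gc$. By \eqref{eq:cover} and the last part of
Claim~\ref{cl:steps},
\[
  1\le\exp\big((\beta\Phi(\tau_\beta)-\Phi(\psi))\,t^2+o(t^2)\big) .
\]
Letting $t\to\infty$ gives $\beta\Phi(\tau_\beta)\ge\Phi(\psi)$.
\end{proof}

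\section{Interactions of full support}\label{sec:landau}

In this section $J(x)>0$ for all $x\ne0$, and we prove
Theorem~\ref{thm:landau}. Part (i) is immediate from
Theorem~\ref{thm:cusp}: choose independent $a,b\in\Z^3\cap n^\perp$ and
take $\beta_0(n)=1/\min\{J(a),J(b)\}$.

\subsection{The zero-temperature limit}

The crystal $W_\infty$ is the Minkowski sum $\sum_xJ(x)[-x,x]$. Its face
$\Fc_\infty(n)$ is a translate of $\sum_{x\perp n}J(x)[-x,x]$, which has
widths $\omega_\infty(n,\xi)=2\sum_{x\perp n}J(x)|x\cdot\xi|$.

\begin{proof}[Proof of Theorem~\ref{thm:landau}(ii)]
Let $n$ be rational. Take finitely many non-zero vectors of
$\Z^3\cap n^\perp$, no two of them equal or opposite. Pair each with a
new vector of $\Z^3\cap n^\perp$ that is not parallel to it, keeping all
the vectors distinct up to sign. For large $\beta$, all of these pairs
are strong nets. Hence \eqref{eq:width} gives
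\begin{equation}\label{eq:liminf}
  \liminf_{\beta\to\infty}\omega_\beta(n,\xi)\ge\omega_\infty(n,\xi)
  \qquad(\xi\perp n).
\end{equation}

We first show that $W_\beta\to W_\infty$. Let $\Pi$ be a plane spanned by
two lattice vectors, and let $L_\beta$ be the perimeter of the orthogonal
projection of $W_\beta$ on $\Pi$. By Cauchy's formula, $L_\beta$ is the
integral of $\tau_\beta$ over the unit circle of $\Pi$. For orthonormal
$n,\xi\in\Pi$, the edge of the projection with outer normal $n$ has
length $\omega_\beta(n,\xi)$.

Perimeter is additive under Minkowski sums, so
$L_\infty=4\sum_xJ(x)|x_\Pi|$, where $x_\Pi$ is the projection of $x$.
Each $x$ with $x_\Pi\ne0$ is orthogonal to exactly two unit vectors of
$\Pi$, and both are rational. Thus at $\beta=\infty$ the lengths of the
edges with rational normals add up to $L_\infty$. By \eqref{eq:liminf}
and Fatou's lemma, $\liminf L_\beta\ge L_\infty$. So the non-negative
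function $\tau_\infty-\tau_\beta$ tends to zero in $L^1$ on the unit
circle of $\Pi$. The functions $\tau_\beta$ are uniformly Lipschitz,
being subadditive and at most $\tau_\infty$, and the union of these
circles is dense in the sphere. It follows that
$\tau_\beta\to\tau_\infty$ uniformly on the sphere. This means that
$W_\beta\to W_\infty$.

Next, let $\Fc$ be a subsequential limit of $\Fc_\beta(n)$, with $n$
rational. It is a compact convex subset of $\Fc_\infty(n)$. By
\eqref{eq:liminf}, it is at least as wide as $\Fc_\infty(n)$ in every
direction of $n^\perp$. Hence $\Fc=\Fc_\infty(n)$.

It remains to compare areas. The polytopes $\sum_{|x|\le R}J(x)[-x,x]$
converge to $W_\infty$ as $R\to\infty$. Each of their facets has a
rational normal $n$ and is contained in a translate of $\Fc_\infty(n)$.
Surface area is continuous on convex bodies, so the sum of
$|\Fc_\infty(n)|$ over rational $n$ is at least $|\partial W_\infty|$.
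Using Fatou's lemma again, with sums over rational $n$,
\[
  \liminf_{\beta\to\infty}\sum_n|\Fc_\beta(n)|\ge\sum_n|\Fc_\infty(n)|
  \ge|\partial W_\infty|=\lim_{\beta\to\infty}|\partial W_\beta| .
\]
Distinct facets overlap in sets of zero area, so the proof is complete.
\end{proof}

\subsection{Counting facets}

We use two elementary facts about lattices. If $\nu\in\Z^3$ is primitive,
then the planar lattice $\Z^3\cap\nu^\perp$ has covolume $|\nu|$. A
planar lattice of covolume $d$ has a basis $a,b$ with $|a|\le|b|$ and
$|a||b|\le2d$.

\begin{proof}[Proof of Theorem~\ref{thm:landau}(iii)]
Let $M$ be large and let $0<\delta<1$. There are at least $2M^3$
primitive vectors $\nu$ with $|\nu|\le M$. Discard those that are
orthogonal to a primitive vector $a$ with $|a|\le\delta\sqrt M$. For such
an $a$, the lattice $\Z^3\cap a^\perp$ has covolume $|a|$ and a basis of
vectors of length at most $2|a|\le M$. So it has at most $9\pi M^2/|a|$
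points of length at most $M$. Summing over $a$, we discard at most
$C\delta^2M^3$ vectors, where $C$ is an absolute constant. Fix $\delta$
with $C\delta^2\le1$.

For each of the remaining vectors $\nu$, of which there are at least
$M^3$, the lattice $\Z^3\cap\nu^\perp$ has a basis with
$\delta\sqrt M<|a|\le|b|\le2\sqrt M/\delta$. Choose $M$ so that
$2\sqrt M/\delta=(c_0\beta)^{1/\alpha}$. Then this basis is a strong net,
and $\nu$ is normal to a facet by Theorem~\ref{thm:cusp}. The number of
facets is therefore at least $M^3=(\delta/2)^6(c_0\beta)^{6/\alpha}$.
\end{proof}

\section{Summary and future work}\label{sec:sum}

We have shown that two strong bonds in a lattice plane suffice to produce
a facet and a rigid interface, whatever the other ferromagnetic couplings
are. For van der Waals forces, every rational plane satisfies this
condition at low enough temperature, and the facets take over the surface
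of the crystal as it is cooled.

Our results bound roughening temperatures from below only. One expects
that at a fixed positive temperature the van der Waals crystal has
finitely many facets, but we do not prove that any facet disappears. Is
the number of facets of order $\beta^{6/\alpha}$ when
$J(x)=|x|^{-\alpha}$, at least for $\alpha=6$?

The constant in the definition of a strong net comes from counting
contours, and we have not optimized it. The estimate of Burton, Cabrera
and Frank suggests a sharp statement. Is $\Fc_\beta(n)$ a facet whenever
the Ising model on $\Z^3\cap n^\perp$, with couplings $J$, is below its
critical temperature? For the coordinate planes of the nearest-neighbor
model this is the result of~\cite{BEF}.

Finally, sorting relies on the interaction being ferromagnetic. Steps on
real crystals also interact through elastic forces, and it would be
interesting to know which facets survive in a model that includes them.

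\end{document}
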